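\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\sig}{\sigma}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Convergence rates for $p$-harmonic functions]
{Convergence Rates for $p$-Harmonic Approximations of Infinity Harmonic
Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
As $p\to\infty$, $p$-harmonic functions with fixed Lipschitz boundary values
converge to an infinity harmonic function. The optimal rate was known to lie
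between $p^{-1/4}$ and $p^{-1}$. We prove that in the plane the optimal exponent
is $1$. The error is $O(\sqrt{\log p}/p)$ in the uniform norm and $O(1/p)$ in
every $L^q$ with $q<\infty$. An example shows that the uniform error need not be
$O(1/p)$. In every dimension we obtain the rate $O(p^{-1/2})$. No regularity of
the domain and no lower bound on the gradient are required. The main tools are
weighted Hessian and Fisher information bounds for the adjoint of the linearized
equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set, and let
$g:\partial\Omega\to\R$ be Lipschitz continuous. We consider the viscosity
solution $u_\infty\in C(\overline\Omega)$ of
\begin{equation}\label{eq:inf}
\begin{cases}
D^2u_\infty Du_\infty\cdot Du_\infty=0&\text{in }\Omega,\\
u_\infty=g&\text{on }\partial\Omega,
\end{cases}
\end{equation}
and, for $p>n$, the weak solution $u_p\in C(\overline\Omega)$ of
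\begin{equation}\label{eq:p}
\begin{cases}
\Div(|Du_p|^{p-2}Du_p)=0&\text{in }\Omega,\\
u_p=g&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Nothing else is assumed about $\Omega$ or $g$, and we write
\[
d:=\diam\Omega,\qquad K:=d\,\Lip(g).
\]
With $\ep=1/(p-2)$, and away from critical points, the equation in \eqref{eq:p}
reads
\begin{equation}\label{eq:visc}
\frac{D^2uDu\cdot Du}{|Du|^2}+\ep\Delta u=0 .
\end{equation}
Thus $p\to\infty$ is a vanishing viscosity limit in which the limiting diffusion
has rank one. Both problems are uniquely solvable, and $u_p\to u_\infty$
uniformly on $\overline\Omega$; see \cite{BDM,Jensen,Lindqvist}. We are
concerned with the size of $u_p-u_\infty$.

\subsection{Background and motivation}

Aronsson \cite{Aronsson67} derived \eqref{eq:inf} as the formal limit of
\eqref{eq:p} in his work on optimal Lipschitz extensions. Bhattacharya,
DiBenedetto, and Manfredi \cite{BDM} justified the limit along subsequences.
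Jensen's uniqueness theorem \cite{Jensen} then gave convergence of the whole
family. These arguments yield no rate.

The best general estimate that we know of is due to Bungert \cite{Bungert}.
Using comparison with fundamental solutions, he proved the uniform rate
$O(p^{-1/4})$, and $O(p^{-1/2})$ when the gradient is bounded away from zero.
He also observed that the rate cannot be better than $1/p$. Indeed, on the
punctured unit ball with $g(x)=|x|$,
\begin{equation}\label{eq:radial}
u_p(x)-u_\infty(x)=|x|^{\frac{p-n}{p-1}}-|x|
\ge\frac{n-1}{p-1}\,|x|\log\frac1{|x|}.
\end{equation}
This left the optimal exponent undetermined in $[1/4,1]$, already for $n=2$.

The nonlinear adjoint method originates in the work of Evans \cite{Evans}, and
Tran \cite{Tran} applied it to stationary problems. Evans and Smart
\cite{EvansSmart} used it for a regularization of \eqref{eq:inf}. They obtained
Hessian bounds weighted by the adjoint density and applied them to the
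differentiability of $u_\infty$. In the plane, Koch, Zhang, and Zhou \cite{KZZ}
exploited the sign and the divergence structure of the Hessian determinant to
prove Sobolev regularity of $|Du_\infty|$. Both ideas are used below.

For uniformly convex Hamilton--Jacobi equations, Chaintron and Daudin \cite{CD}
(in the quadratic case) and Cirant and Goffi \cite{CG} improved the vanishing
viscosity rate from $O(\sqrt\ep)$ to $O(\ep|\log\ep|)$. The proof in \cite{CD}
relies on the entropy of an adjoint density. Qi \cite{Qi} reached the same rate
when the limiting equation contains a degenerate diffusion $a(x)\Delta u$. His
key step is to move a derivative onto the adjoint density $\sig$. The resulting
term involves $D\sig$ only through the Fisher information weighted by the
degenerate diffusion, which the entropy identity controls with no negative power
of $\ep$. We carry this idea over to \eqref{eq:visc}, where there is no convex
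Hamiltonian and the diffusion depends on the solution.

\subsection{Main results}

Our first theorem, together with \eqref{eq:radial}, shows that the optimal
exponent in the plane is $1$.

\begin{thm}\label{thm:point}
Let $n=2$. There is a universal constant $C$ such that, for $p\ge3$,
\[
\|u_p-u_\infty\|_{L^\infty(\Omega)}\le CK\,\frac{\sqrt{\log p}}{p}.
\]
\end{thm}

After averaging there is no logarithm, and one also has a rate for the
gradients. We write $\log_+=\max\{\log,0\}$.

\begin{thm}\label{thm:avg}
Let $n=2$. There is a universal constant $C$ such that, for $p\ge3$ and every
probability density $r$ on $\Omega$,
\begin{equation}\label{eq:avg}
\int_\Omega|u_p-u_\infty|\,r\,dx
\le\frac{CK}{p}\left(1+\int_\Omega r\log_+(d^2r)\,dx\right)^{1/2}.
\end{equation}
Moreover, for $1\le q<\infty$,
\begin{align}
\|u_p-u_\infty\|_{L^q(\Omega)}&\le CKd^{2/q}\,\frac{\sqrt q}{p},
\label{eq:Lq}\\
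\|Du_p-Du_\infty\|_{L^2(\Omega)}
&\le\Lip(g)\left(\frac{|\Omega|}{p-2}\right)^{1/2}.\label{eq:grad}
\end{align}
\end{thm}

By \eqref{eq:radial}, the order $1/p$ in \eqref{eq:avg} and \eqref{eq:Lq} is
sharp. One might expect the same order in the uniform norm, but this is false.

\begin{thm}\label{thm:lower}
There are a bounded open set $\Omega\subset\R^2$, a Lipschitz function $g$, and
$c>0$ such that, for all sufficiently large $p$,
\[
\|u_p-u_\infty\|_{L^\infty(\Omega)}\ge c\,\frac{\log\log p}{p}.
\]
\end{thm}

In arbitrary dimension, the first part of our argument doubles the general
exponent of \cite{Bungert}.

\begin{thm}\label{thm:sqrt}
Let $n\ge2$. There is a constant $C=C(n)$ such that, for $p>n$,
\[
\|u_p-u_\infty\|_{L^\infty(\Omega)}\le CKp^{-1/2}.
\]
\end{thm}

Two questions are not answered here. In the plane we do not identify the exact
uniform correction, which lies between $\log\log p$ and $\sqrt{\log p}$. For
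$n\ge3$ we only place the optimal exponent in $[1/2,1]$.

\subsection{Idea of the proof}

Let $u$ solve \eqref{eq:visc}, and put $\nu=Du/|Du|$ and
$A=\nu\otimes\nu+\ep I$. Testing the equation for $\partial_\ep u$ against an
adjoint density $\sig$ reduces the problem to bounding
\[
\int\Delta u\,\sig\,dx=-\int|Du|\,\nu\cdot D\sig\,dx .
\]
A weighted Hessian estimate, combined with a bound on $\int|Du|\sig\,dx$, shows
that the left side is $O(\ep^{-1/2})$. This proves Theorem~\ref{thm:sqrt}.

On the right side, $\sig$ is differentiated only in the direction $\nu$, in
which $A$ does not degenerate. As in \cite{Qi}, it is therefore enough to
control the Fisher information weighted by $A$. The entropy identity contains
the divergence of the drift of the linearized operator. In the plane this
divergence is a Jacobian determinant with a favorable sign, and this fact takes
the place of uniform convexity. To remove the logarithm after averaging, we also
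push $\sig$ forward by $Du$ and expand in Fourier modes. The example in
Theorem~\ref{thm:lower} comes from a lacunary sum of solutions of the heat
equation.

Section~\ref{sec:point} contains the proofs of Theorems~\ref{thm:sqrt}
and~\ref{thm:point}. Theorem~\ref{thm:avg} is proved in Section~\ref{sec:avg},
and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

\section{Pointwise estimates}\label{sec:point}

By translation and scaling we may assume that
\[
d=1,\qquad 0\in\partial\Omega,\qquad g(0)=0,\qquad\Lip(g)\le1 .
\]
Then $\overline\Omega\subset\overline B_1$, $|g|\le1$, and
$|u_p-u_\infty|\le1$. Hence it suffices to treat
\[
\ep_0:=\frac1{p-2}\le\frac1{8n}.
\]
For $0<\ep\le\ep_0$ we write $u^\ep:=u_{2+1/\ep}$. Constants $C$ depend only on
$n$.

We begin by replacing \eqref{eq:p} with a smooth problem whose boundary values
are locally constant. Let $\{y_i\}$ be a maximal subset of $\partial\Omega$ with
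$|y_i-y_j|\ge\ep_0$ for $i\ne j$, and set
\[
\rho:=\frac{\ep_0}4,\qquad G:=B_3\setminus\bigcup_i\overline{B_\rho(y_i)} .
\]
For $0<\ep\le\ep_0$ and $0<\del<1$, let $v=v^{\ep,\del}$ solve
\begin{equation}\label{eq:v}
\begin{cases}
A:D^2v=0&\text{in }G,\\
v=g(y_i)&\text{on }\partial B_\rho(y_i),\\
v=0&\text{on }\partial B_3,
\end{cases}
\end{equation}
where
\[
W:=(|Dv|^2+\del^2)^{1/2},\qquad\nu:=\frac{Dv}{W},\qquad
A:=\nu\otimes\nu+\ep I .
\]
This is the Euler--Lagrange equation of $\int_GW^{2+1/\ep}dx$. It is uniformly
elliptic, with smooth coefficients that depend only on $Dv$. It therefore
satisfies the comparison principle and has a unique solution
$v\in C^\infty(\overline G)$; see \cite[Chapters 10, 13, and 14]{GT}. We extend
$v$ to $B_\rho(y_i)$ by the constant $g(y_i)$.

Put
\[
S:=\frac{D^2v}{W},\qquad P:=I-\nu\otimes\nu,\qquad
Q:=\tr(SAS)=|S\nu|^2+\ep|S|^2 .
\]
Then $DW=WS\nu$ and $D\nu=PS$, and \eqref{eq:v} says that
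$S\nu\cdot\nu=-\ep\tr S$. The linearization of \eqref{eq:v} is
\begin{equation}\label{eq:L}
L\phi:=A:D^2\phi+2PS\nu\cdot D\phi
=W^{-1/\ep}\Div\bigl(W^{1/\ep}AD\phi\bigr).
\end{equation}
Since $Lv_{x_k}=0$ for each $k$, every smooth function $\psi$ satisfies
\begin{equation}\label{eq:chain}
L[\psi(Dv)]=D^2\psi(Dv):\bigl(D^2v\,A\,D^2v\bigr).
\end{equation}
The operator $L$ has no zeroth-order term. By the implicit function theorem,
$\ep\mapsto v$ is thus $C^1$ with values in $C^{2,1/2}(\overline G)$, and
$w:=\partial_\ep v$ solves
\begin{equation}\label{eq:w}
Lw=-\Delta v\quad\text{in }G,\qquad w=0\quad\text{on }\partial G .
\end{equation}

\begin{lem}\label{lem:approx}
There is $\Lambda=\Lambda(n)>1$ such that $W\le\Lambda$ in $G$. Moreover, for
$0<\ep\le\ep_0$,
\[
\limsup_{\del\to0}\|v^{\ep,\del}-u^\ep\|_{L^\infty(\Omega)}\le C\ep_0 .
\]
\end{lem}

\begin{proof}
Let $\alpha:=1-2n\ep_0\in[3/4,1)$ and $b(t):=4(t^\alpha-\rho^\alpha)$. On
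$[\rho,4]$ we have $2\le b'\le4\rho^{-2n\ep_0}\le C$. For the function
$b(|x-y_i|)$ we thus have $|\nu|^2\ge1/2$, and the operator in \eqref{eq:v}
equals
\[
(|\nu|^2+\ep)b''+(n-1)\ep\frac{b'}t
\le\bigl(-n\ep_0+(n-1)\ep\bigr)\frac{b'}t\le0 .
\]
This function is at least $2(|y_i-y_j|-2\rho)\ge|y_i-y_j|$ on
$\partial B_\rho(y_j)$ for $j\ne i$, and at least $1$ on $\partial B_3$. By
comparison,
\[
|v(x)-g(y_i)|\le b(|x-y_i|)\qquad\text{in }G .
\]
Comparison with affine functions gives $|v(x)|\le3-e\cdot x$ for every unit
vector $e$. Since $v$ is locally constant on $\partial G$, these barriers give
$|Dv|\le C$ on $\partial G$. The maximum principle for $v_{x_k}$ extends the
bound to $G$.

As $\del\to0$, the functions $v^{\ep,\del}$ converge uniformly to the minimizer
$v^{\ep,0}$ of $\int_G|Dv|^{2+1/\ep}dx$ with the same boundary values. This
follows from the Lipschitz bound, lower semicontinuity, and uniqueness of the
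minimizer. Next, $|x-y_i|^\alpha$ is $(2+1/\ep)$-superharmonic in $\Omega$, so
$|u^\ep(x)-g(y_i)|\le|x-y_i|^\alpha$ on $\overline\Omega$. At points of
$\overline\Omega$ within distance $\ep_0$ of some $y_i$ we obtain
\[
|v^{\ep,0}-u^\ep|\le C\ep_0+\ep_0^\alpha\le C\ep_0 .
\]
These points include $\partial\Omega$ and $\overline\Omega\setminus G$. The
comparison principle in $\Omega\cap G$ completes the proof.
\end{proof}

Let $r\in C_c^\infty(B_3)$ satisfy $r\ge0$ and $\int r\,dx\le1$. The adjoint
density $\sig$ is the solution of
\begin{equation}\label{eq:adj}
-L^*\sig=r\quad\text{in }G,\qquad\sig=0\quad\text{on }\partial G .
\end{equation}
By \eqref{eq:L}, $\sig=W^{1/\ep}\zeta$, where $-L\zeta=W^{-1/\ep}r$ in $G$ and
$\zeta=0$ on $\partial G$. In particular, $\sig$ is smooth on $\overline G$ and
nonnegative. Green's formula gives
\begin{equation}\label{eq:green}
\int_G\sig L\phi\,dx=\int_{\partial G}\phi\,d\omega-\int_Gr\phi\,dx,
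\end{equation}
where $\omega$ has density $-AD\sig\cdot\mathbf n\ge0$ and $\mathbf n$ is the
outer normal. The choice $\phi=1$ shows that $\omega$ has mass at most $1$.
Hence, for every real or complex $\phi\in C^2(\overline G)$,
\begin{equation}\label{eq:dual}
\left|\int_G\sig L\phi\,dx\right|\le2\|\phi\|_{L^\infty(G)} .
\end{equation}
Taking $\phi=w$ in \eqref{eq:green} and integrating in $\ep$, we find for
$0<\eta<\ep_0$ that
\begin{equation}\label{eq:rep}
\int_{B_3}(v^{\ep_0,\del}-v^{\eta,\del})\,r\,dx
=\int_\eta^{\ep_0}\int_G\Delta v\,\sig\,dx\,d\ep .
\end{equation}
We shall always send $\del\to0$ first and $\eta\to0$ afterwards. The phrase
\emph{for small $\del$} means: for all $\ep\in[\eta,\ep_0]$ and all $\del$ below
a threshold depending only on $n$, $\eta$, and $\|r\|_{L^\infty}$.

Given $x_0\in\Omega$, we may choose $r$ so that
\begin{equation}\label{eq:r}
\operatorname{supp}r\subset B_{\ep_0}(x_0),\qquad\int r\,dx=1,\qquad
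r\le C\ep_0^{-n}.
\end{equation}
For this choice, \eqref{eq:rep} and both parts of Lemma~\ref{lem:approx} yield
\begin{equation}\label{eq:reduce}
|u^{\ep_0}(x_0)-u^\eta(x_0)|\le C\ep_0+
\limsup_{\del\to0}\int_\eta^{\ep_0}\left|\int_G\Delta v\,\sig\,dx\right|d\ep .
\end{equation}

In the next lemma, the bound on $\int WQ\sig\,dx$ is of the type found in
\cite{EvansSmart}. The bound on $\int W\sig\,dx$ is what allows the gradient to
vanish.

\begin{lem}\label{lem:hess}
For small $\del$,
\begin{equation}\label{eq:hess}
\int_GW(1+Q)\,\sig\,dx\le C,\qquad
\int_GQ\,\sig\,dx\le C(1+|\log\del|).
\end{equation}
\end{lem}

\begin{proof}
Since $S\nu\cdot\nu=-\ep\tr S$,
\[
AS\nu\cdot S\nu=\ep^2(\tr S)^2+\ep|S\nu|^2\le n\ep Q\le\frac Q8 .
\]
By \eqref{eq:chain}, $LW=W(Q-AS\nu\cdot S\nu)$ and
$L\log W=Q-2AS\nu\cdot S\nu$. Thus
\begin{equation}\label{eq:LW}
\tfrac12WQ\le LW\le WQ,\qquad L\log W\ge\tfrac12Q .
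\end{equation}
As $\del\le W\le\Lambda$, \eqref{eq:dual} gives $\int_GWQ\sig\,dx\le C$ and the
second bound in \eqref{eq:hess}.

Using $|x|\le3$ and $|PS\nu|\le\sqrt Q$, we next compute
\begin{equation}\label{eq:Lx}
L|x|^2\ge2|\nu|^2+2n\ep-12\sqrt Q .
\end{equation}
The right side is at least $\ep-CQ/\ep$. So \eqref{eq:dual} gives
$\int_G\sig\,dx\le C\ep^{-2}(1+|\log\del|)$, and therefore
$\del\int_G\sig\,dx\le1$ for small $\del$. Finally, $W|\nu|^2\ge W-\del$, and
\eqref{eq:LW} and \eqref{eq:Lx} imply
\begin{align*}
L(W|x|^2)&=WL|x|^2+|x|^2LW+4W\,AS\nu\cdot x\\
&\ge2W-2\del-CW\sqrt Q\ \ge\ W-2\del-CWQ .
\end{align*}
One more application of \eqref{eq:dual} gives $\int_GW\sig\,dx\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
We have $|\Delta v|\le\sqrt n\,W|S|\le\sqrt{n/\ep}\;W(1+Q)$. By
\eqref{eq:reduce} and Lemma~\ref{lem:hess},
\[
|u^{\ep_0}(x_0)-u^\eta(x_0)|
\le C\ep_0+C\int_\eta^{\ep_0}\frac{d\ep}{\sqrt\ep}\le C\sqrt{\ep_0}.
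\]
The theorem follows as $\eta\to0$.
\end{proof}

From now on $n=2$. The improvement in the plane comes from the following
pointwise identities, which hold for every smooth solution of $A:D^2v=0$.

\begin{lem}\label{lem:structure}
Let $J:=-\det D^2v$ and $V:=(\nu\cdot D)\nu-(\Div\nu)\nu$. Then $J\ge0$,
\begin{equation}\label{eq:cof}
D^2v\,A\,D^2v=J\,(\det A)A^{-1},
\end{equation}
and
\begin{equation}\label{eq:div}
L\phi=\Div(AD\phi)+V\cdot D\phi,\qquad\Div V=\frac{2\del^2J}{W^4}\ge0 .
\end{equation}
\end{lem}

\begin{proof}
The $2\times2$ matrix $N:=A^{1/2}D^2v\,A^{1/2}$ is symmetric and has zero trace.
Hence $N^2=-(\det N)I=J(\det A)I$. This gives $J\ge0$ and \eqref{eq:cof}.

Since $(\nu\cdot D)\nu=PS\nu$ and $\Div A=(\nu\cdot D)\nu+(\Div\nu)\nu$, the
formula for $L$ follows from \eqref{eq:L}. In $\Div V$ the second derivatives of
$\nu$ cancel, and
\[
\Div V=\tr\bigl((D\nu)^2\bigr)-(\tr D\nu)^2=-2\det D\nu=-2\det P\det S .
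\]
It remains to note that $\det P=\del^2/W^2$ and $\det S=-J/W^2$.
\end{proof}

We can now bound the Fisher information of the adjoint density.

\begin{lem}\label{lem:fisher}
We have $\|\sig\|_{L^\infty}\le C\|r\|_{L^\infty}/\ep$ and
\begin{equation}\label{eq:fisher}
\int_G\frac{AD\sig\cdot D\sig}{1+\sig}\,dx\le\int_Gr\log(1+\sig)\,dx .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:div}, the adjoint equation is $-\Div(AD\sig)+\Div(\sig V)=r$. Let
$T$ be Lipschitz and nondecreasing on $[0,\infty)$, with $T(0)=0$, and put
$\widetilde T(s):=\int_0^stT'(t)\,dt\ge0$. Two integrations by parts give
\[
\int_GT(\sig)\Div(\sig V)\,dx=\int_G\widetilde T(\sig)\Div V\,dx\ge0 .
\]
Consequently,
\begin{equation}\label{eq:T}
\int_GT'(\sig)\,AD\sig\cdot D\sig\,dx\le\int_GT(\sig)\,r\,dx .
\end{equation}
The choice $T(s)=\log(1+s)$ proves \eqref{eq:fisher}.

The uniform bound follows by Stampacchia's truncation argument. For
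$\lambda\ge0$ let $Y(\lambda):=\int_G(\sig-\lambda)_+dx$ and
$a(\lambda):=|\{\sig>\lambda\}|$, so that $Y'=-a$ almost everywhere. Put
$\gamma:=\|r\|_{L^\infty}/\ep$. The planar Sobolev inequality and \eqref{eq:T}
with $T(s)=(s-\lambda)_+$ give
\[
Y\le a^{1/2}\|D(\sig-\lambda)_+\|_{L^1}
\le a\,\|D(\sig-\lambda)_+\|_{L^2}\le a\sqrt{\gamma Y}.
\]
Thus $\sqrt{Y(0)}\le|G|\sqrt\gamma$, and $(\sqrt Y)'\le-1/(2\sqrt\gamma)$ as
long as $Y>0$. It follows that $\sig\le2|G|\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Fix $x_0\in\Omega$ and take $r$ as in \eqref{eq:r}. By Lemma~\ref{lem:fisher},
$\sig\le C\ep^{-3}$, so the right side of \eqref{eq:fisher} is at most
$C|\log\ep|$. We integrate by parts and use
$(\nu\cdot D\sig)^2\le AD\sig\cdot D\sig$. For small $\del$,
Lemmas~\ref{lem:approx} and~\ref{lem:hess} give
\begin{align*}
\left|\int_G\Delta v\,\sig\,dx\right|
&=\left|\int_GW\,\nu\cdot D\sig\,dx\right|\\
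&\le\left(\int_GW^2(1+\sig)\,dx\right)^{1/2}
\left(\int_G\frac{AD\sig\cdot D\sig}{1+\sig}\,dx\right)^{1/2}
\le C|\log\ep|^{1/2}.
\end{align*}
Inserting this in \eqref{eq:reduce} and sending $\eta\to0$, we conclude that
\[
|u_p(x_0)-u_\infty(x_0)|\le C\ep_0+C\int_0^{\ep_0}|\log\ep|^{1/2}d\ep
\le C\ep_0|\log\ep_0|^{1/2}.\qedhere
\]
\end{proof}

\begin{rem}
The identity $\Div V=\tr((D\nu)^2)-(\Div\nu)^2$ holds in every dimension, but
the sign is lost for $n\ge3$. For example, $\nu=x/|x|$ gives
$\Div V=-(n-1)(n-2)|x|^{-2}$. This is why the entropy argument is restricted to
the plane.
\end{rem}

\section{The averaged error estimates}\label{sec:avg}

The setting and notation are those of Section~\ref{sec:point}, with $n=2$. We
would like to bound the right side of \eqref{eq:fisher} by the entropy of $r$.
That would require a bound on $\int\sig\,dx$, whereas Lemma~\ref{lem:hess}
controls only $\int W\sig\,dx$. We therefore insert the weight $W$ in the
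entropy identity. The next lemma handles the extra term that this produces.

\begin{lem}\label{lem:square}
For small $\del$, we have $\displaystyle\int_GWQ\,\sig^2\,dx\le C$.
\end{lem}

\begin{proof}
On $\{|Dv|\le\del\}$ we have $W\le2\del$. By Lemmas~\ref{lem:hess}
and~\ref{lem:fisher}, this set contributes at most
$C\del(1+|\log\del|)\|r\|_{L^\infty}/\ep$, which is at most $1$ for small
$\del$.

To treat its complement, define
\[
\bar\sig(\xi):=\sum_{x\in G,\ Dv(x)=\xi}\sig(x),\qquad
\xi=t(\cos\theta,\sin\theta)\in B_\Lambda .
\]
By the area formula, $\int_G\sig\,h(Dv)J\,dx=\int\bar\sig h\,d\xi$ for bounded
Borel $h$. In particular, $\bar\sig$ is integrable. Taking traces in
\eqref{eq:cof} gives $W^2Q=J\tr A\le2J$. A sum of squares of nonnegative numbers
is at most the square of their sum, so the area formula also gives
\begin{equation}\label{eq:area}
\int_{\{|Dv|>\del\}}WQ\sig^2dx
\le2\int_{\{|Dv|>\del\}}\frac{\sig^2J}{|Dv|}\,dx
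\le2\int_\del^\Lambda\!\int_0^{2\pi}\bar\sig^2\,d\theta\,dt .
\end{equation}

By \eqref{eq:chain} and \eqref{eq:cof}, $L[\psi(Dv)]=J\,(\mathcal K\psi)(Dv)$,
where
\[
\mathcal K\psi:=\left(\ep I+
\frac{\xi^\perp\otimes\xi^\perp}{|\xi|^2+\del^2}\right):D^2\psi .
\]
With $\beta(t):=t^2/(t^2+\del^2)$, this operator has the polar form
\[
t\,\mathcal K\psi
=\ep(t\psi_t)_t+\beta\psi_t+\frac{\ep+\beta}{t}\,\psi_{\theta\theta}.
\]
Note that $\beta\ge1/2$ for $t\ge\del$. Inequality \eqref{eq:dual} becomes
\begin{equation}\label{eq:hodo}
\left|\int_0^\Lambda\!\int_0^{2\pi}\bar\sig\;t\,\mathcal K\psi\,d\theta\,dt
\right|\le2\|\psi\|_{L^\infty(B_\Lambda)}
\qquad\text{for }\psi\in C^\infty(\overline B_\Lambda).
\end{equation}
We use it to estimate the Fourier coefficients
$m_j(t):=\int_0^{2\pi}\bar\sig\,e^{ij\theta}d\theta$.

First let $0\le h\in C_c^\infty((\del,\Lambda))$. Let $\chi$ solve
$\ep(t\chi)'+\beta\chi=h$ with $\chi=0$ on $[0,\del]$. Then $\chi\ge0$, and
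integrating the equation gives $\int_0^\Lambda\chi\,dt\le2\int h\,dt$. Applying
\eqref{eq:hodo} to $\psi=\int_0^t\chi$, we get $\int m_0h\,dt\le4\int h\,dt$.
Hence
\begin{equation}\label{eq:m0}
|m_j|\le m_0\le4\qquad\text{a.e. in }(\del,\Lambda).
\end{equation}

Now let $j\ne0$, and let $h\in C_c^\infty((\del,\Lambda))$ be real with
$|h|\le1$. Let $\psi$ be the smooth solution of
$\mathcal K\psi=h(t)e^{ij\theta}/t$ in $B_\Lambda$ that vanishes on
$\partial B_\Lambda$. Since $\mathcal K$ commutes with rotations, uniqueness
gives $\psi=z(t)e^{ij\theta}$, where $z(0)=z(\Lambda)=0$ and
\[
\ep tz''+(\ep+\beta)z'-\frac{(\ep+\beta)j^2}{t}\,z=h .
\]
The imaginary part of $z$ vanishes by the maximum principle. At a positive
maximum or a negative minimum of $z$ we have $(\ep+\beta)j^2|z|\le t|h|$. Such a
point therefore lies in $(\del,\Lambda)$, and $|z|\le2\Lambda/j^2$. By
\eqref{eq:hodo}, $|\int m_jh\,dt|\le4\Lambda/j^2$. Taking the supremum over $h$
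for the real and imaginary parts separately, we obtain
\begin{equation}\label{eq:mj}
\int_\del^\Lambda|m_j|\,dt\le\frac{8\Lambda}{j^2}.
\end{equation}
Parseval's identity, \eqref{eq:m0}, and \eqref{eq:mj} now give
\[
\int_\del^\Lambda\!\int_0^{2\pi}\bar\sig^2\,d\theta\,dt
=\frac1{2\pi}\sum_{j\in\mathbb Z}\int_\del^\Lambda|m_j|^2dt\le C .
\]
In view of \eqref{eq:area}, this proves the lemma.
\end{proof}

\begin{prop}\label{prop:weighted}
For small $\del$,
\[
\int_GW\,\frac{AD\sig\cdot D\sig}{1+\sig}\,dx\le C\,\mathcal E(r),
\qquad\text{where }\mathcal E(r):=1+\int r\log_+r\,dx .
\]
\end{prop}

\begin{proof}
Let $\Gamma(s):=(1+s)\log(1+s)-s$. Then $\Gamma(0)=\Gamma'(0)=0$, and for
$s\ge0$ we have $0\le\Gamma(s)\le s^2$ and $s\Gamma'(s)\ge\Gamma(s)$. By
\eqref{eq:div} and \eqref{eq:adj},
\[
L^*[\Gamma(\sig)]=-r\log(1+\sig)+\frac{AD\sig\cdot D\sig}{1+\sig}
+\bigl(\sig\Gamma'(\sig)-\Gamma(\sig)\bigr)\Div V ,
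\]
and the last term is nonnegative. Multiply by $W$ and integrate. Both
$\Gamma(\sig)$ and its gradient vanish on $\partial G$, so
\[
\int_GW\,\frac{AD\sig\cdot D\sig}{1+\sig}\,dx
\le\int_GWr\log(1+\sig)\,dx+\int_G\Gamma(\sig)\,LW\,dx .
\]
Since $r\log(1+\sig)\le r\log_+r+1+\sig$, Lemmas~\ref{lem:approx}
and~\ref{lem:hess} bound the first integral on the right by $C\mathcal E(r)$.
The second is at most $C$, by \eqref{eq:LW} and Lemma~\ref{lem:square}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
Let $r\in C_c^\infty(\Omega)$ with $r\ge0$ and $\int r\,dx\le1$. For small
$\del$, Lemma~\ref{lem:hess} and Proposition~\ref{prop:weighted} give
\[
\left|\int_G\Delta v\,\sig\,dx\right|^2
\le\int_GW(1+\sig)\,dx\int_GW\,\frac{AD\sig\cdot D\sig}{1+\sig}\,dx
\le C\,\mathcal E(r).
\]
Insert this in \eqref{eq:rep}, use Lemma~\ref{lem:approx}, and let $\del\to0$
and then $\eta\to0$. The result is
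\[
\left|\int_\Omega(u_p-u_\infty)\,r\,dx\right|\le C\ep_0\,\mathcal E(r)^{1/2}.
\]
Truncation and mollification do not increase $\mathcal E$. So the inequality
extends to all measurable $r\ge0$ on $\Omega$ with $\int r\,dx\le1$. Applying it
to the restrictions of $r$ to $\{u_p>u_\infty\}$ and to $\{u_p<u_\infty\}$
proves \eqref{eq:avg}.

If $F:=\{p|u_p-u_\infty|>\lambda\}$ has positive measure, then \eqref{eq:avg}
with $r=\mathbf 1_F/|F|$ gives $\lambda^2\le C(1+\log_+(1/|F|))$. Hence
$|F|\le Ce^{-\lambda^2/C}$, and integration in $\lambda$ gives \eqref{eq:Lq}.

It remains to prove \eqref{eq:grad}. For this we drop the normalization and
allow any $\ep_0=1/(p-2)>0$. Extend $g$ to $\R^2$ with the same Lipschitz
constant $\ell$. Let $g_k\to g$ be mollifications, and let
$\Omega_k\Subset\Omega$ be smooth open sets increasing to $\Omega$. Solve
$A:D^2v=0$ in $\Omega_k$ with $v=g_k$ on $\partial\Omega_k$, and call the
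solution $v_k^{\ep,\del}$. Minimality and H\"older's inequality give
\[
\int_{\Omega_k}W^2dx\le(\ell^2+\del^2)|\Omega| .
\]
Multiply \eqref{eq:w}, now posed in $\Omega_k$, by $-w$ and use \eqref{eq:div}.
We find
\[
\int_{\Omega_k}\bigl((\nu\cdot Dw)^2+\ep|Dw|^2\bigr)dx
\le-\int_{\Omega_k}W\,\nu\cdot Dw\,dx
\le\int_{\Omega_k}\Bigl((\nu\cdot Dw)^2+\frac{W^2}4\Bigr)dx .
\]
Thus $\|Dw\|_{L^2}\le\|W\|_{L^2}/(2\sqrt\ep)$, and integration in $\ep$ yields
\[
\|Dv_k^{\ep_0,\del}-Dv_k^{\eta,\del}\|_{L^2(\Omega_k)}^2
\le(\ell^2+\del^2)|\Omega|\,\ep_0 .
\]
As $\del\to0$, $v_k^{\ep,\del}$ converges weakly in $W^{1,2+1/\ep}(\Omega_k)$ to
the $(2+1/\ep)$-harmonic function with boundary values $g_k$. By comparison,
that function differs from $u^\ep$ by at most
$\max_{\partial\Omega_k}|g_k-u^\ep|$, which tends to $0$ as $k\to\infty$. We let
$\del\to0$, $k\to\infty$, and $\eta\to0$ in this order. Weak lower
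semicontinuity of the $L^2$ norm gives \eqref{eq:grad}.
\end{proof}

\section{A lower bound in the uniform norm}\label{sec:lower}

The hodograph transformation turns the planar infinity Laplace equation into a
heat equation; see Aronsson \cite{Aronsson68} and Brustad \cite{Brustad}. We
apply it to a sum of $M$ exponential solutions with lacunary frequencies. The
correction of order $\ep$ is then governed by the entropy of the $M$ terms.
Throughout this section $M$ is a large integer, and constants are independent of
$M$.

For $1\le j\le M$, let $\lambda_j:=2^{j-1}4^M$. On the $(f,\theta)$-plane define
\[
E_j:=e^{\lambda_j\theta-\lambda_j^2f},\qquad
U:=\frac1M\sum_{j=1}^ME_j,\qquad
H:=\frac1M\sum_{j=1}^ME_j\log E_j .
\]
With $\mathcal D:=\partial_f+\partial_\theta^2$, we have
\begin{equation}\label{eq:heat}
\mathcal DE_j=0,\qquad\mathcal DU=0,\qquad\mathcal DH=-U_f .
\end{equation}
For fixed $f$, the function $U$ increases from $0$ to $\infty$ in $\theta$, with
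$U_\theta>0$. So $(U,f)$ are coordinates, and in these coordinates
\[
R_M:=\left\{(f,\theta):\ 0<f<\lambda_1^{-2},\ \tfrac12<U<2\right\}
\]
is a rectangle. On $\overline R_M$ we have
\begin{equation}\label{eq:bounds}
E_j\le2M,\qquad-\log2\le\lambda_1\theta\le1+\log(2M),\qquad
\frac{\lambda_1}2\le U_\theta\le2\lambda_M .
\end{equation}
The upper bound for $\theta$ follows from $E_1\le2M$. The lower bound holds
because $U\le e^{\lambda_1\theta}$ when $\theta<0$ and $f\ge0$.

Put $\nu:=(\cos\theta,\sin\theta)$ and $\tau:=(-\sin\theta,\cos\theta)$, and
define
\[
\psi:=-\frac1M\sum_{j=1}^M\frac{E_j}{1+\lambda_j^2},\qquad
X:=e^{-f}(\psi_f\,\nu+\psi_\theta\,\tau).
\]

\begin{lem}\label{lem:example}
The map $X$ is a diffeomorphism of $\overline R_M$ onto the closure of the open
set $\Omega_M:=X(R_M)$. The function $u:=U\circ X^{-1}$ is smooth and infinity
harmonic, with $Du=e^f\nu$. On $\overline\Omega_M$,
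\begin{equation}\label{eq:thin}
\Lip(u)\le C,\qquad|x-(u(x),0)|\le2^{-M-2}.
\end{equation}
Let $L_0$ be the linearization at $u$ of $v\mapsto|Dv|^{-2}D^2vDv\cdot Dv$.
Identifying functions on $R_M$ and on $\Omega_M$ through $X$, we have
\begin{equation}\label{eq:L0}
\Delta u=-\frac{e^{2f}}{U_\theta^2}\,U_f,\qquad
L_0\phi=\frac{e^{2f}}{U_\theta^2}\,\mathcal D\phi .
\end{equation}
\end{lem}

\begin{proof}
From $\mathcal D\psi=0$ and $\psi_f-\psi=U$ we obtain
\begin{equation}\label{eq:dX}
dX=e^{-f}\bigl(\nu\,dU+U_\theta\,\tau\,df\bigr).
\end{equation}
Thus $X$ is a local diffeomorphism. Join two points $(U,f)$ and $(U',f')$ of the
rectangle by a segment with $f$ constant, followed by a segment with $U$
constant. Let $a$ and $b$ be the corresponding increments of $X$. Since
$|\theta|\le\pi/8$ by \eqref{eq:bounds}, $a$ lies within angle $\pi/8$ of
$\pm e_1$ and $b$ lies within angle $\pi/8$ of $\pm e_2$. Hence
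$|a+b|\ge\frac12\max\{|a|,|b|\}$. Also $|a|\ge\frac12|U-U'|$, and $b\ne0$ if
$f\ne f'$. This proves that $X$ is injective and that $\Lip(u)\le C$.

Next, $X=e^{-f}((U+\psi)\nu+\psi_\theta\tau)$ and
$|\psi|,|\psi_\theta|\le2/\lambda_1$. So \eqref{eq:bounds} gives
$|X-(U,0)|\le CM4^{-M}$, which completes the proof of \eqref{eq:thin}.

By \eqref{eq:dX}, $Du=e^f\nu$, and the directional derivatives in $x$ are
\[
\partial_\nu=\frac{e^f}{U_\theta}\,\partial_\theta,\qquad
\partial_\tau=\frac{e^f}{U_\theta}
\Bigl(\partial_f-\frac{U_f}{U_\theta}\,\partial_\theta\Bigr).
\]
In particular $\partial_\nu|Du|=0$, so $u$ is infinity harmonic. The formula for
$\Delta u$ follows from $\Delta u=e^f(\partial_\nu f+\partial_\tau\theta)$.
Finally, write $\phi=\Phi(Du)$ and note that $D^2u\,\nu=e^{2f}U_\theta^{-1}\tau$.
Since $L_0u_{x_k}=0$, we obtain as in \eqref{eq:chain} that
\[
L_0\phi=e^{4f}U_\theta^{-2}\,D^2\Phi\,\tau\cdot\tau
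=e^{2f}U_\theta^{-2}(\phi_f+\phi_{\theta\theta}).\qedhere
\]
\end{proof}

We next construct a corrector that is much larger on the boundary than at one
interior point. Set $\mu:=\frac18\log M$ and
\[
\phi:=H+\frac{2\mu}3(2-U)+h(f),\qquad h(f):=\frac{\mu}{1+\mu\lambda_M^2f}.
\]

\begin{lem}\label{lem:gap}
The point $z_M:=(\lambda_M^{-2},0)$ belongs to $R_M$, and
\[
\min_{\partial R_M}\phi\ge\mu-1,\qquad\phi(z_M)\le\frac{2\mu}3+2 .
\]
\end{lem}

\begin{proof}
At $z_M$ we have $E_j=\exp(-4^{j-M})$. Thus $1-2/M\le U\le1$, $H\le0$, and
$h\le1$, which proves the assertions about $z_M$.

Everywhere $H\ge-1/e$. This gives $\phi\ge\mu-1$ on the sides $\{f=0\}$ and
$\{U=1/2\}$. On the other two sides, we claim that there is a set of indices
$\mathcal I$ with
\begin{equation}\label{eq:few}
\#\mathcal I\le\sqrt M,\qquad\sum_{j\in\mathcal I}E_j\ge\frac M4 .
\end{equation}
Granting this, convexity of $s\log s$ gives
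\[
\phi\ge H\ge\frac14\log\frac{\sqrt M}4-\frac1e\ge\mu-1 .
\]

On $\{f=\lambda_1^{-2}\}$, take $\mathcal I:=\{j:E_j\ge1/4\}$. The bound on the
sum follows from $U\ge1/2$. By \eqref{eq:bounds},
\[
\log E_j\le2^{j-1}\bigl(1+\log(2M)-2^{j-1}\bigr).
\]
So $j\in\mathcal I$ forces $2^{j-1}\le3+\log(2M)$, and \eqref{eq:few} holds.

On $\{U=2\}$, take $\mathcal I:=\{j:E_j\ge3/2\}$. Then
$\sum_{\mathcal I}E_j\ge M/2$. Let $k$ and $l$ be the least and greatest
elements of $\mathcal I$. We have $\lambda_k\theta\ge\log(3/2)$ and
$\theta>\lambda_lf$. If $l>k$, it follows that
\[
\log(2M)\ge\log E_{l-1}\ge\tfrac12\lambda_{l-1}\theta
\ge2^{\,l-k-2}\log(3/2).
\]
Hence $l-k\le C\log\log M$, and \eqref{eq:few} holds again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We first work in $\Omega_M$, with boundary values $u$. By uniqueness,
$u_\infty=u$ there. By \eqref{eq:heat}, \eqref{eq:bounds}, and \eqref{eq:L0},
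\[
\Delta u-L_0\phi=-\frac{e^{2f}}{U_\theta^2}\,h'(f)\ge e^{-CM}.
\]
We also have $|Du|\ge1$. By \eqref{eq:bounds} and the formulas for
$\partial_\nu$ and $\partial_\tau$, the first and second $x$-derivatives of $u$
and $\phi$ are bounded by $e^{CM}$. Let $\ep=1/(p-2)$ and $v:=u-\ep\phi$. Taylor
expansion shows that, for a suitable constant $C_1$ and all $\ep\le e^{-C_1M}$,
we have $|Dv|\ge1/2$ and
\[
\frac{D^2vDv\cdot Dv}{|Dv|^2}+\ep\Delta v
\ge\ep(\Delta u-L_0\phi)-e^{CM}\ep^2>0 .
\]
Thus $v+\ep(\mu-1)$ is $p$-subharmonic. By Lemma~\ref{lem:gap}, it is at most
$u$ on $\partial\Omega_M$. Comparison with $u_p$ gives
\begin{equation}\label{eq:gap}
(u_p-u_\infty)(X(z_M))\ge\ep\left(\frac{\log M}{24}-3\right)
\qquad\text{for }\ep\le e^{-C_1M}.
\end{equation}

Now fix a large $M_0$ and let
\[
\Omega:=\bigcup_{M\ge M_0}\bigl(\Omega_M+2^{-M}e_2\bigr).
\]
On the closure of each piece, let $g$ be the translate of the corresponding
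function $u$. By \eqref{eq:thin}, $\Omega$ is bounded, and the $M$th piece is at
distance at least $2^{-M-3}$ from all later ones. Moreover, on the $M$th piece
$|g(x)-x_1|\le2^{-M-2}$ and $\Lip(g)\le C$. Hence $g$ is Lipschitz on the union
and extends to $\overline\Omega$. The Dirichlet problems decouple on the pieces.
For large $p$, we apply \eqref{eq:gap} with
$M=\lfloor C_1^{-1}\log(p-2)\rfloor$ and obtain the theorem.
\end{proof}

\begin{rem}
The set $\Omega$ above has infinitely many components only so that one example
serves for all large $p$. Each $\Omega_M$ is a curvilinear quadrilateral with
$K\le C$. So \eqref{eq:gap} also rules out a bound $CK/p$ with a universal
constant $C$ on simply connected, piecewise smooth domains.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Aronsson67}
G. Aronsson, \emph{Extension of functions satisfying Lipschitz conditions},
Ark. Mat. \textbf{6} (1967), 551--561.

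\bibitem{Aronsson68}
G. Aronsson, \emph{On the partial differential equation
$u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Ark. Mat. \textbf{7} (1968),
395--425.

\bibitem{BDM}
T. Bhattacharya, E. DiBenedetto, and J. Manfredi, \emph{Limits as $p\to\infty$
of $\Delta_pu_p=f$ and related extremal problems}, Rend. Sem. Mat. Univ.
Politec. Torino, special issue (1989), 15--68.

\bibitem{Brustad}
K. K. Brustad, \emph{The infinity-potential in the square}, preprint, 2022.

\bibitem{Bungert}
L. Bungert, \emph{The convergence rate of $p$-harmonic to infinity-harmonic
functions}, Comm. Partial Differential Equations \textbf{48} (2023), 1323--1339.

\bibitem{CD}
L.-P. Chaintron and S. Daudin, \emph{Optimal rate of convergence in the
vanishing viscosity for quadratic Hamilton--Jacobi equations}, arXiv:2502.09103.

\bibitem{CG}
M. Cirant and A. Goffi, \emph{Convergence rates for the vanishing viscosity
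approximation of Hamilton--Jacobi equations: the convex case}, preprint, 2025.

\bibitem{Evans}
L. C. Evans, \emph{Adjoint and compensated compactness methods for
Hamilton--Jacobi PDE}, Arch. Ration. Mech. Anal. \textbf{197} (2010),
1053--1088.

\bibitem{EvansSmart}
L. C. Evans and C. K. Smart, \emph{Adjoint methods for the infinity Laplacian
partial differential equation}, Arch. Ration. Mech. Anal. \textbf{201} (2011),
87--113.

\bibitem{GT}
D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of
Second Order}, Springer, 2001.

\bibitem{Jensen}
R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of
the gradient}, Arch. Rational Mech. Anal. \textbf{123} (1993), 51--74.

\bibitem{KZZ}
H. Koch, Y. R.-Y. Zhang, and Y. Zhou, \emph{An asymptotic sharp Sobolev
regularity for planar infinity harmonic functions}, J. Math. Pures Appl.
\textbf{132} (2019), 457--482.

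\bibitem{Lindqvist}
P. Lindqvist, \emph{Notes on the Infinity Laplace Equation}, Springer, 2016.

\bibitem{Qi}
J. Qi, \emph{Convergence rates for vanishing viscosity approximations of
possibly degenerate viscous Hamilton--Jacobi equations}, arXiv:2607.05186.

\bibitem{Tran}
H. V. Tran, \emph{Adjoint methods for static Hamilton--Jacobi equations},
Calc. Var. Partial Differential Equations \textbf{41} (2011), 301--319.

\end{thebibliography}

\end{document}
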